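\documentclass{amsart}
\usepackage{amssymb}

\title{The Kernel of the K\"unneth Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\To}{\rightarrow}
\newcommand{\tensor}{\otimes}
\newcommand{\tmax}{\otimes_{\max}}
\newcommand{\tmin}{\otimes_{\min}}
\newcommand{\iso}{\cong}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\kaz}{\mathsf k}

\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\Seq}{\mathcal S}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
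\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\begin{abstract}
We show that the K\"unneth map $K_*(A) \tensor K_*(B) \To K_*(A \tensor B)$ can fail to be injective, even rationally, and even for the maximal tensor product. We construct a simple separable unital $C^*$-algebra whose unit class has infinite order but square zero. The example comes from a property of $\mathrm{II}_1$ factors. If $p$ and $q$ are projections of the same trace $t$, then $p \tensor 1$ and $1 \tensor q$ are unitarily equivalent in the maximal tensor product whenever $t$ is algebraic, and this happens for only countably many $t$. In the minimal tensor product it happens for every $t$, and we determine the kernel of the K\"unneth map exactly.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the external product in the $K$-theory of $C^*$-algebras, which is given on projections by $[p] \times [q] = [p \tensor q]$. For any $C^*$-completion $A \tensor B$ of the algebraic tensor product, it defines the \emph{K\"unneth map}
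$$K_*(A) \tensor K_*(B) \To K_*(A \tensor B).$$
Schochet \cite{Schochet82} proved that if $A$ is in the bootstrap class, then this map is injective, and its cokernel is a Tor group. The examples of Skandalis \cite{Skandalis88} show that this theorem does not extend to all $C^*$-algebras, for either the minimal or the maximal tensor product; see \cite{Uuye11}. In those counterexamples, one factor has no $K$-theory, while the tensor product has some. They refute the description of the cokernel, but they leave the other half of the problem open: is the K\"unneth map always injective?

Injectivity is most plausible for the maximal tensor product, because the K\"unneth map of every other completion factors through that one. We show that it fails even there.

\begin{theorem}\label{Introduction.A}
There is a simple separable unital $C^*$-algebra $B$ such that $[1]$ has infinite order in $K_0(B)$, but $[1] \times [1] = 0$ in $K_0(B \tmax B)$. In particular, the K\"unneth map of the pair $(B,B)$ is not rationally injective for any $C^*$-norm.
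\end{theorem}

The source of this example is a familiar class of algebras. If $\M$ and $\N$ are $\mathrm{II}_1$ factors, then $K_0(\M) = K_0(\N) = \RR$ and $K_1(\M) = K_1(\N) = 0$, so the domain of the K\"unneth map is $\RR \tensor_\ZZ \RR$. Let $p \in \M$ and $q \in \N$ be projections of the same trace $t$. The classes of $p \tensor 1$ and $1 \tensor q$ are the images of $t \tensor 1$ and $1 \tensor t$, and these tensors are distinct when $t$ is irrational. The K\"unneth formula therefore predicts that $p \tensor 1$ and $1 \tensor q$ are inequivalent in any $C^*$-tensor product, although they are of course equivalent in the von Neumann tensor product. Here is what actually happens:

\begin{theorem}\label{Introduction.B}
Let $\M$ and $\N$ be $\mathrm{II}_1$ factors, and let $p \in \M$ and $q \in \N$ be projections of the same trace $t$. If $t$ is algebraic, then $p \tensor 1$ and $1 \tensor q$ are unitarily equivalent in $\M \tmax \N$. For all but countably many $t$, they have different classes in $K_0(\M \tmax \N)$.
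\end{theorem}

\begin{theorem}\label{Introduction.C}
In the same situation, $p \tensor 1$ and $1 \tensor q$ are unitarily equivalent in $\M \tmin \N$ for every $t$. The kernel of the K\"unneth map $\RR \tensor_\ZZ \RR \To K_0(\M \tmin \N)$ is equal to the kernel of the multiplication map $\RR \tensor_\ZZ \RR \To \RR$.
\end{theorem}

We think of these theorems as moving a number across the tensor sign. A positive integer can always be moved, because a finite-dimensional vector space may be attached to either factor. For the same reason, we can move a finite-dimensional representation of a compact group $G$ from a representation of $G$ in $\M$ to a representation of $G$ in $\N$. Inside a $\mathrm{II}_1$ factor, we can also \emph{divide} by a representation, provided that its character has no zeros. Thus, we can move a ratio of two characters, and after passing to invariant vectors, we find that we have moved the integral of that ratio, which is often irrational. The difficulty is that the projection onto the invariant vectors is defined by a weak integral, so it appears to lie only in the von Neumann tensor product. We resolve this by taking $G = SO(5)$, which has a dense subgroup with Kazhdan's property (T).

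That subgroup was found by Margulis \cite{Margulis80} and Sullivan \cite{Sullivan81}. The use of property (T) to produce unexpected projections in tensor products goes back to Skandalis \cite{Skandalis88} and Wassermann \cite{Wassermann91}; see also Ozawa \cite{Ozawa03}. The closest earlier work that I know is Ozawa's recent proof that the hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal \cite{Ozawa26}. It places finite-dimensional representations of a Kazhdan group in that factor with geometrically decaying weights, and works with the invariant vectors of a tensor product; Section \ref{Minimal} uses the same device. Kazhdan projections in maximal tensor products also appear in the recent papers of Bunke and Duenzinger \cite{BunkeDuenzinger26} and of Moradi \cite{Moradi26}. The cancellation in Section \ref{Minimal} is a form of the Eilenberg swindle, and the separability argument of Section \ref{Counting} is of the kind used by Junge and Pisier \cite{JungePisier95}.

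Sections 2 and 3 state the results that we quote, on $K$-theory and on the group $SO(5)$, respectively. Section 4 constructs a pairing from class functions on $SO(5)$ to $K$-theory. Section 5 uses it to move algebraic numbers across the maximal tensor product, and Section 6 uses it to move all real numbers across the minimal one. Section 7 shows that only countably many numbers can be moved in the maximal case. Section 8 turns these equalities into unitary equivalences, which finishes the proofs of Theorems \ref{Introduction.B} and \ref{Introduction.C}. Section 9 proves Theorem \ref{Introduction.A}, and draws consequences for $E$-theory, for $K$-theory with real coefficients, and for general von Neumann algebras. Section 10 gives a geometric reading of the results, and says what remains open. Section 11 is an appendix on the characters of $SO(5)$.

A reader who wants only a nonzero element in the kernel of the maximal K\"unneth map can find one in Sections 4 and 5.

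\section{Background: $K$-Theory}

We use Blackadar's book \cite{Blackadar98} as a general reference. For all $C^*$-algebras $A$ and $B$, the external product is a biadditive map $K_0(A) \times K_0(B) \To K_0(A \tmax B)$. It is natural for $*$-homomorphisms, associative, and commutative up to the flip. We write $x \times y$ both for this product and for its image in $K_0(A \tmin B)$.

If $A$ and $B$ are unital, then $A \tmax B$ is the inductive limit of the algebras $A \tmax B_0$, where $B_0$ ranges over the separable unital $C^*$-subalgebras of $B$. Indeed, the unital representations of either algebra are the commuting pairs of unital representations of $A$ and $B$. Likewise, $A \tmax A$ is the inductive limit of the algebras $A_0 \tmax A_0$. The functor $K_0$ preserves inductive limits, whether or not the connecting maps are injective. Thus, finitely many equations between $K_0$-classes that hold in such a limit already hold at some stage.

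We also need the stability of Murray--von Neumann equivalence. If $P_n$ and $Q_n$ are projections in a $C^*$-algebra, and $w_n$ are elements such that $\|w_n^*w_n - P_n\| \To 0$ and $\|w_nw_n^* - Q_n\| \To 0$, then $P_n$ is equivalent to $Q_n$ for all large $n$.

Let $\M$ be a $\mathrm{II}_1$ factor. We write $\tau$ for its tracial state, and $\Tr$ for the unnormalized extension of $\tau$ to $M_n(\M)$. Two projections in $M_n(\M)$ are equivalent iff they have the same trace, and we use $\Tr$ to identify $K_0(\M)$ with $\RR$. Thus, if $\N$ is another $\mathrm{II}_1$ factor and $s, r \in \RR$, then $s \times r$ denotes a class in the $K$-theory of a tensor product of $\M$ and $\N$; the ordinary product is written $sr$. The hyperfinite $\mathrm{II}_1$ factor is denoted by $\R$. It is isomorphic to $M_n(\R)$ for each $n$, and it embeds unitally into every von Neumann algebra of type $\mathrm{II}_1$.

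The following results are used only to make the algebra in Theorem \ref{Introduction.A} simple and unital. By the work of Kumjian \cite{Kumjian04} and Pimsner \cite{Pimsner97}, every separable unital $C^*$-algebra has a unital embedding into a separable, simple, purely infinite $C^*$-algebra that induces an isomorphism on $K$-theory. By the work of Cuntz \cite{Cuntz81}, in a unital, simple, purely infinite $C^*$-algebra, every $K_0$-class is the class of a nonzero projection, and every nonzero projection dominates the range of an isometry.

\section{Background: The Rotation Group}

Throughout the paper, $G = SO(5)$, and integrals over $G$ or over the circle $\TT$ are taken with respect to the Haar probability measure. We write $\chi_\pi$ and $d_\pi$ for the character and the dimension of a finite-dimensional unitary representation $\pi$. A \emph{virtual character} is an integer combination of finitely many characters; the virtual characters form a ring. Every element of $G$ is conjugate to its inverse, so all characters are real-valued, and every irreducible representation is self-conjugate.

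The eigenvalues of an element of $G$ have the form $1, z_1^{\pm 1}, z_2^{\pm 1}$, for $z_1, z_2 \in \TT$. The Weyl integration formula \cite{BrockerTomDieck85} says that the integral of a class function over $G$ is its integral over $\TT^2$ against the density
$$\Delta(z_1,z_2) = \tfrac 1 8 \, \bigl|(1-z_1)(1-z_2)(1-z_1z_2)(1-z_1z_2^{-1})\bigr|^2.$$
This density is a Laurent polynomial with rational coefficients, and it is unchanged if we exchange the variables or invert either of them. Therefore, for every continuous function $\phi: \TT \To \CC$,
\begin{equation}\label{Rotation.A}
\int_G \tr \phi(g) \, dg = \phi(1) + \int_\TT \phi\, w,
\end{equation}
where $\tr$ is the usual trace on $M_5(\CC)$, and $w(z) = 4\int_\TT \Delta(z, \cdot)$. We will use only that $w$ is a nonzero Laurent polynomial with rational coefficients.

Two further facts about $G$ are proved in the appendix:

\begin{lemma}\label{Rotation.B}
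Every smooth real-valued class function on $G$ is of the form $\sum_\pi m_\pi \chi_\pi$, where $\pi$ ranges over the irreducible representations, the coefficients $m_\pi$ are real, and $\sum_\pi |m_\pi| d_\pi < \infty$.
\end{lemma}

\begin{lemma}\label{Rotation.C}
There are distinct irreducible characters $\chi_0 = 1, \chi_1, \chi_2, \ldots$ of $G$, with $\chi_k$ of dimension at most $5^k$, such that the multiplicity of $\chi_j$ in $\chi_1\chi_k$ is $1$ if $|j-k| = 1$, and is $0$ otherwise.
\end{lemma}

The group $G$ has a countable dense subgroup $\Gamma$ which, as a discrete group, has property (T) \cite{Margulis80, Sullivan81}; see also \cite[Section 6.4]{BekkaHarpeValette08}. We fix such a subgroup. Property (T) implies that the full group $C^*$-algebra $C^*(\Gamma)$ contains a projection $\kaz$, the \emph{Kazhdan projection}, whose image in every unitary representation of $\Gamma$ is the projection onto the invariant vectors \cite{AkemannWalter81}. In a strongly continuous representation of $G$, the $\Gamma$-invariant vectors are just the $G$-invariant vectors.

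\section{Class Functions as Representations}\label{Class}

This section constructs the pairing on which our calculations rest.

\begin{definition}
Let $A$ be a unital $C^*$-algebra. A \emph{representation over $A$} is a homomorphism $u$ from $\Gamma$ to the unitary group of a corner $e M_n(A) e$, where $e = u(1)$ is a projection. Two representations $u$ and $u'$ are \emph{equivalent} if there is a rectangular matrix $x$ over $A$ such that $x^*x = u(1)$, $xx^* = u'(1)$, and $xu(g)x^* = u'(g)$ for all $g \in \Gamma$.
\end{definition}

A representation $u$ over $A$ extends to a $*$-homomorphism $C^*(\Gamma) \To M_n(A)$, so it determines a class $[u(\kaz)] \in K_0(A)$. This class depends only on the equivalence class of $u$, and it is additive for direct sums.

If $v$ is a representation over $B$, then $g \mapsto u(g) \tensor v(g)$ is a representation $u \tensor v$ over any $C^*$-completion $A \tensor B$. This operation respects equivalence, and it distributes over direct sums up to equivalence. In particular, if $\pi$ is a finite-dimensional unitary representation of $G$, then $u \tensor \pi$ is a representation over $A$, and $\pi \tensor v$ is a representation over $B$.

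We call a representation over a $\mathrm{II}_1$ factor \emph{continuous} if it extends to a strongly continuous representation of $G$ in the same corner. Its \emph{character} is then the function $g \mapsto \Tr u(g)$ on $G$.

\begin{definition}
Let $\A$ be the space of functions $a = \sum_\pi m_\pi \chi_\pi$ on $G$, with $m_\pi \in \RR$ and $\sum_\pi |m_\pi| d_\pi < \infty$. The \emph{spectrum} of $a$ is the set of irreducible representations $\pi$ for which $m_\pi \neq 0$. Let $\A_+$ consist of those $a \in \A$ whose coefficients are all nonnegative.
\end{definition}

Such a series converges uniformly, so $m_\pi = \int_G a \chi_\pi$. In particular, the coefficient of the trivial character is $\int_G a$.

\begin{lemma}\label{Class.A}
Let $\M$ be a $\mathrm{II}_1$ factor. The character defines a bijection from the equivalence classes of continuous representations over $\M$ onto $\A_+$. If $u$ has character $a$, then $\Tr u(\kaz) = \int_G a$.
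\end{lemma}

\begin{proof}
Let $u$ be continuous, with values in $M_n(\M)$. By the Peter--Weyl theorem, the weak integrals $e^\pi_{ij} = d_\pi \int_G \overline{\pi(g)_{ij}}\, u(g) \, dg$ are mutually orthogonal systems of matrix units in $M_n(\M)$, and
\begin{equation}\label{Class.B}
u(g) = \sum_\pi \sum_{i,j} \pi(g)_{ij}\, e^\pi_{ij}
\end{equation}
in the strong operator topology. The character of $u$ is therefore $\sum_\pi m_\pi \chi_\pi$, with $m_\pi = \Tr e^\pi_{11}$ and $\sum_\pi m_\pi d_\pi = \Tr u(1)$. The projection $u(\kaz)$ is the matrix unit belonging to the trivial representation, which proves the last claim.

Equivalent representations have the same character on $\Gamma$, and hence on $G$. Conversely, suppose that $u'$ has the same character as $u$, and has matrix units $f^\pi_{ij}$. For each $\pi$, there is a partial isometry $x_\pi$ from $e^\pi_{11}$ to $f^\pi_{11}$. The strongly convergent sum $\sum_{\pi} \sum_i f^\pi_{i1} x_\pi e^\pi_{1i}$ is then an equivalence from $u$ to $u'$.

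Finally, given $\sum_\pi m_\pi \chi_\pi \in \A_+$, choose an integer $n \geq \sum_\pi m_\pi d_\pi$. The factor $M_n(\M)$ contains an orthogonal family consisting of $d_\pi$ projections of trace $m_\pi$ for each $\pi$. Complete them to systems of matrix units, and define $u$ by \eqref{Class.B}.
\end{proof}

Tensoring a continuous representation with $\pi$ multiplies its character by $\chi_\pi$. Hence, $\A$ is closed under multiplication by virtual characters.

From here through Section \ref{Counting}, we fix $\mathrm{II}_1$ factors $\M$ and $\N$. The symbol $\M \tensor \N$ stands for either their maximal or their minimal tensor product.

\begin{definition}
For $a, b \in \A_+$, choose continuous representations $u$ over $\M$ and $v$ over $\N$, with characters $a$ and $b$ respectively, and define
$$\langle a, b\rangle = [(u \tensor v)(\kaz)] \in K_0(\M \tensor \N).$$
By Lemma \ref{Class.A}, this pairing is well defined and biadditive. Since $\A = \A_+ - \A_+$, it extends uniquely to a biadditive pairing on $\A \times \A$.
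\end{definition}

Biadditivity implies that $\langle \lambda a, b \rangle = \langle a, \lambda b \rangle$ for rational $\lambda$, because $\langle a/n, b\rangle = n \langle a/n, b/n\rangle = \langle a, b/n\rangle$. We have no such rule for real scalars. In the next proposition, we regard real numbers as constant functions on $G$.

\begin{proposition}\label{Class.C}
Let $a, b \in \A$.
\begin{enumerate}
\item For every virtual character $\chi$, we have $\langle \chi a, b \rangle = \langle a, \chi b\rangle$.
\item For all $s, r \in \RR$, we have $\langle s, b \rangle = s \times \int_G b$ and $\langle a, r \rangle = (\int_G a) \times r$.
\item If the tensor product is minimal, and $a$ and $b$ have disjoint spectra, then $\langle a, b\rangle = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each element of $\A$ is the difference of two elements of $\A_+$ whose spectra are contained in its own. By biadditivity, we may therefore assume that $a$ and $b$ are the characters of continuous representations $u$ and $v$, that $\chi = \chi_\pi$, and that $s, r \geq 0$.

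For (1), the representations $(u \tensor \pi) \tensor v$ and $u \tensor (\pi \tensor v)$ are given by the same matrices over $\M \tensor \N$.

For (2), the constant function $s$ is the character of the representation $g \mapsto p$, where $p$ is a projection of trace $s$. Its tensor product with $v$ extends to the $*$-homomorphism $c \mapsto p \tensor v(c)$ on $C^*(\Gamma)$. Thus, $\langle s, b \rangle = [p \tensor v(\kaz)] = s \times \int_G b$ by Lemma \ref{Class.A}. The other equation is symmetric.

For (3), represent $\M$ and $\N$ faithfully and normally. The minimal tensor product acts faithfully on the tensor product of the two Hilbert spaces. There, $u \tensor v$ is the restriction to $\Gamma$ of a direct sum of representations $\pi \tensor \pi'$ of $G$, with $\pi$ and $\pi'$ irreducible and inequivalent. Since $\pi$ is self-conjugate, Schur's lemma shows that none of them has a nonzero invariant vector. Hence, $(u \tensor v)(\kaz) = 0$.
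\end{proof}

\section{The Maximal Tensor Product}\label{Maximal}

We first give a name to the numbers that can be moved across the tensor sign.

\begin{definition}
A real number $t$ is \emph{balanced} for $\M \tensor \N$ if $(st) \times r = s \times (tr)$ in $K_0(\M \tensor \N)$ for all $s, r \in \RR$.
\end{definition}

Sums, differences and products of balanced numbers are clearly balanced. So is the inverse of a nonzero balanced number $t$, since $(s/t) \times r = (s/t) \times (t (r/t)) = s \times (r/t)$. Thus, the balanced numbers form a subfield of $\RR$.

\begin{theorem}\label{Maximal.A}
Every real algebraic number is balanced for $\M \tmax \N$.
\end{theorem}

Let's say that a real number is a \emph{$G$-period} if it is of the form $\int_G H/F$, where $H$ and $F$ are virtual characters, and $F$ has no zeros. The $G$-periods form a $\QQ$-subspace of $\RR$ that contains $\QQ$. The theorem is the conjunction of the following two lemmas.

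\begin{lemma}\label{Maximal.B}
Every $G$-period is balanced for $\M \tmax \N$.
\end{lemma}

\begin{proof}
Let $t = \int_G H/F$. The function $a = 1/F$ is a smooth real-valued class function, so it is in $\A$ by Lemma \ref{Rotation.B}. Let $s, r \in \RR$. We apply Proposition \ref{Class.C}, first moving $F$ to the left, and then moving $H$ to the right:
\begin{align*}
(st) \times r &= \langle sHa, r \rangle = \langle sHa, F \cdot ra \rangle = \langle F \cdot sHa, ra \rangle \\
&= \langle sH, ra\rangle = \langle s, rHa \rangle = s \times (tr). \qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{Maximal.C}
Every real algebraic number is a $G$-period.
\end{lemma}

\begin{proof}
Let $t$ be a real algebraic number, which we may assume to be irrational. Choose a rational $\rho > 0$ such that every other complex conjugate of $t$ over $\QQ$ is at distance greater than $2\rho$ from $t$. Choose a rational $c$ with $|t - c| < \rho$, and let $\alpha = (t-c)/\rho$. Then $\QQ(\alpha) = \QQ(t)$ and $0 < |\alpha| < 1$, and every other conjugate of $\alpha$ has modulus greater than $1$. There are infinitely many choices for $c$, so we may also arrange that $w(\alpha) \neq 0$, where $w$ is the Laurent polynomial in \eqref{Rotation.A}.

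Let $f \in \ZZ[z]$ be an irreducible polynomial with root $\alpha$. Its only root in the closed unit disk is $\alpha$, and that root is simple. Choose $m \geq 1$ so that $z^{m-1}w(z)$ is a polynomial. For each integer $j \geq 0$, define
$$\phi_j(z) = \frac{z^{m+j}}{f(z)}, \qquad F(g) = \det f(g), \qquad H_j(g) = F(g) \tr \phi_j(g).$$
If $\lambda_1, \ldots, \lambda_5$ are the eigenvalues of $g$, then
$$F(g) = \prod_i f(\lambda_i), \qquad H_j(g) = \sum_i \lambda_i^{m+j} \prod_{l \neq i} f(\lambda_l).$$
Both are symmetric polynomials in the eigenvalues with integer coefficients. The elementary symmetric polynomials are the characters of the exterior powers of $\CC^5$, so $F$ and $H_j$ are virtual characters. The function $F$ has no zeros because $f$ has none on $\TT$.

By \eqref{Rotation.A} and the residue theorem,
$$\int_G \frac{H_j}{F} = \frac 1 {f(1)} + \frac 1 {2\pi i} \oint_{|z|=1} \frac{z^{m+j-1}w(z)}{f(z)}\, dz = \frac 1 {f(1)} + \alpha^j \cdot \frac{\alpha^{m-1}w(\alpha)}{f'(\alpha)}.$$
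Thus, $\alpha^j \gamma$ is a $G$-period for every $j \geq 0$, where $\gamma = \alpha^{m-1}w(\alpha)/f'(\alpha)$ is a nonzero element of the field $\QQ(\alpha)$. These numbers span $\QQ(\alpha)$ over $\QQ$, so $t$ is a $G$-period.
\end{proof}

In particular, the nonzero element $\sqrt 2 \tensor 1 - 1 \tensor \sqrt 2$ of the rational vector space $\RR \tensor_\ZZ \RR$ is in the kernel of the K\"unneth map, for every $C^*$-norm.

\section{The Minimal Tensor Product}\label{Minimal}

For the minimal norm, we also have part (3) of Proposition \ref{Class.C}. It allows us to treat the digits of an arbitrary real number one at a time.

\begin{theorem}\label{Minimal.A}
Every real number is balanced for $\M \tmin \N$.
\end{theorem}

Let $\Seq$ be the space of real sequences $a = (a_k)_{k \geq 0}$ with $\sum_k |a_k| 5^k < \infty$. Sequences are multiplied termwise, and terms with negative index are taken to be zero. The space $\Seq$ is preserved by the left shift $(La)_k = a_{k+1}$ and by the right shift $(Sa)_k = a_{k-1}$. Using the characters of Lemma \ref{Rotation.C}, we define
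$$\tilde a = \sum_k a_k \chi_k \in \A, \qquad \{a, b\} = \langle \tilde a, \tilde b \rangle \in K_0(\M \tmin \N).$$
The next lemma says that $\{a,b\}$ behaves in two respects like an infinite sum $\sum_k a_k \times b_k$.

\begin{lemma}\label{Minimal.B}
Let $a, b \in \Seq$.
\begin{enumerate}
\item If $n$ is a bounded sequence of integers, then $\{na, b\} = \{a, nb\}$.
\item $\{a, b\} = a_0 \times b_0 + \{La, Lb\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $I_1, \ldots, I_m$ is a finite partition of $\NN$, then by Proposition \ref{Class.C}(3),
\begin{equation}\label{Minimal.C}
\{a, b\} = \sum_{i=1}^m \{1_{I_i} a, 1_{I_i} b\}.
\end{equation}
Applying this to the level sets of $n$ reduces (1) to the case of a constant sequence $n$, which is biadditivity.

For (2), the partition of $\NN$ into $\{0\}$ and its complement, together with Proposition \ref{Class.C}(2), gives $\{a,b\} = a_0 \times b_0 + \{SLa, SLb\}$. It remains to show that $\{Sa, Sb\} = \{a, b\}$ for all $a, b \in \Seq$. By \eqref{Minimal.C}, we may assume that $a$ and $b$ are both supported on a single residue class $I$ modulo $3$.

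By Lemma \ref{Rotation.C}, the coefficient of $\chi_j$ in $\chi_1 \tilde a$ is $a_{j-1} + a_{j+1}$. If $(Sb)_j \neq 0$, then $j - 1 \in I$, so $a_{j+1} = 0$, and this coefficient is $(Sa)_j$. Therefore, $\chi_1 \tilde a - \widetilde{Sa}$ and $\widetilde{Sb}$ have disjoint spectra. Similarly, the coefficient of $\chi_j$ in $\chi_1 \widetilde{Sb}$ is $b_{j-2} + b_j$, which is $b_j$ when $j \in I$. Therefore, $\tilde a$ and $\chi_1 \widetilde{Sb} - \tilde b$ have disjoint spectra. Parts (1) and (3) of Proposition \ref{Class.C} now give
\[
\{Sa, Sb\} = \langle \chi_1 \tilde a, \widetilde{Sb} \rangle = \langle \tilde a, \chi_1 \widetilde{Sb} \rangle = \{a, b\}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Minimal.A}]
It is enough to consider $t \in [0,1)$. Let $x_k$ be the fractional part of $100^k t$, and let $n_k = 100 x_k - x_{k+1}$. Thus, $x_0 = t$, and the numbers $n_k \in \{0, \ldots, 99\}$ are the digits of $t$ in base $100$.

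Given $s, r \in \RR$, define $a, b \in \Seq$ by $a_k = 10^{-k} s$ and $b_k = 10^{-k} r$. Then $L(xa) = 10xa - na/10$ and $Lb = b/10$, so Lemma \ref{Minimal.B}(2) gives
$$\{xa, b\} = (st) \times r + \{10xa, b/10\} - \{na/10, b/10\}.$$
By biadditivity, $\{10xa, b/10\} = \{xa, b\}$. Cancelling this class from both sides, we obtain
$$(st) \times r = \{na/10, b/10\}.$$
The same calculation for $\{a, xb\}$ yields $s \times (tr) = \{a/10, nb/10\}$. These two classes are equal by Lemma \ref{Minimal.B}(1).
\end{proof}

\begin{corollary}\label{Minimal.D}
The K\"unneth map $\RR \tensor_\ZZ \RR \To K_0(\M \tmin \N)$ has the same kernel as the multiplication map $\RR \tensor_\ZZ \RR \To \RR$.
\end{corollary}

\begin{proof}
The K\"unneth map factors through multiplication, because $s \times r = (sr) \times 1$. Multiplication factors through the K\"unneth map, because the trace $\tau \tensor \tau$ takes the value $sr$ on $s \times r$.
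\end{proof}

\section{Counting Balanced Numbers}\label{Counting}

Theorem \ref{Minimal.A} does not extend to the maximal norm. The reason is that an equation in the $K$-theory of a maximal tensor product survives when one factor is replaced by an approximate copy of itself.

\begin{proposition}\label{Counting.A}
There are only countably many $t \in \RR$ such that $t \times 1 = 1 \times t$ in $K_0(\M \tmax \N)$.
\end{proposition}

\begin{proof}
These numbers form a group that contains $\ZZ$, so it suffices to consider the set $T$ of those in $[0,1]$. For each $t \in T$, choose projections $p_t \in \M$ and $q_t \in \N$ of trace $t$. Choose a separable unital $C^*$-subalgebra $B_t \subseteq \N$ containing $q_t$ such that $[p_t \tensor 1] = [1 \tensor q_t]$ in $K_0(\M \tmax B_t)$. Finally, choose a sequence $x^t = (x^t_0, x^t_1, \ldots)$ that generates $B_t$, with $x^t_0 = q_t$.

Let $\mathcal P$ be the countable set of noncommutative $*$-polynomials in countably many variables, with coefficients in $\QQ + i\QQ$. Each $t \in T$ determines a point $(\|P(x^t)\|)_{P \in \mathcal P}$ in the separable metrizable space $\RR^{\mathcal P}$. Suppose that $T$ is uncountable. Then these points are not all distinct and isolated from one another. Thus, there are $t \in T$ and a sequence $t_n \in T \setminus \{t\}$ such that $\|P(x^{t_n})\| \To \|P(x^t)\|$ for all $P \in \mathcal P$.

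Let $D = \M \tmin \N$, and let $D_\infty = \ell^\infty(D)/c_0(D)$. The assignment $P(x^t) \mapsto (1 \tensor P(x^{t_n}))_n$ is isometric, so it extends to a unital $*$-homomorphism $B_t \To D_\infty$. Its image commutes with the constant sequences from $\M \tensor 1$, so we obtain a unital $*$-homomorphism $\M \tmax B_t \To D_\infty$. It follows that for some $k$, the projections $(p_t \tensor 1)_n \oplus 1_k$ and $(1 \tensor q_{t_n})_n \oplus 1_k$ are equivalent in $M_{k+1}(D_\infty)$.

Lifting a partial isometry between them to a bounded sequence, we find that $(p_t \tensor 1) \oplus 1_k$ is equivalent to $(1 \tensor q_{t_n}) \oplus 1_k$ in $M_{k+1}(D)$ for all large $n$. The trace $\tau \tensor \tau$ then gives $t = t_n$, which is a contradiction.
\end{proof}

\begin{corollary}
The canonical map $K_0(\M \tmax \N) \To K_0(\M \tmin \N)$ has uncountable kernel.
\end{corollary}

\begin{proof}
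By Theorem \ref{Minimal.A}, this kernel contains the image of the homomorphism $t \mapsto t \times 1 - 1 \times t$ on $\RR$. That homomorphism has countable kernel by Proposition \ref{Counting.A}.
\end{proof}

\section{Unitaries from $K$-Theory}

An equality in $K_0$ gives only a stable equivalence of projections. In our case, the isomorphism $M_n(\R) \iso \R$ removes the need to stabilize.

\begin{lemma}\label{Unitaries.A}
Let $\tensor$ denote either the maximal or the minimal tensor product. Let $t \in [0,1]$, and suppose that $t \times 1 = 1 \times t$ in $K_0(\R \tensor \R)$. If $p$ and $q$ are projections of trace $t$ in $\mathrm{II}_1$ factors $\M$ and $\N$, then $p \tensor 1$ and $1 \tensor q$ are unitarily equivalent in $\M \tensor \N$.
\end{lemma}

\begin{proof}
We may assume that $0 < t < 1$. Let $e \in \R$ be a projection of trace $t$. Let $P$, $Q$ and $E$ be the classes of $e \tensor 1$, $1 \tensor e$ and $1 \tensor 1$ in the Murray--von Neumann semigroup of $\R \tensor \R$. By assumption, $P + kE = Q + kE$ for some $k \geq 1$. For an integer $m \geq k/t$, the class $kE$ is a summand of both $mP$ and $mQ$, so
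$$P + mP = Q + mP, \qquad P + mQ = Q + mQ.$$
Applying each of these equations $m$ times, we obtain $2mP = mP + mQ = 2mQ$.

In other words, the projections $(1_{2m} \tensor e) \tensor 1$ and $1 \tensor e$ are equivalent in $M_{2m}(\R) \tensor \R$. Choose unital embeddings $M_{2m}(\R) \To \M$ and $\R \To \N$. After composing them with inner automorphisms, we may assume that they take $1_{2m} \tensor e$ to $p$, and $e$ to $q$. Thus, $p \tensor 1$ is equivalent to $1 \tensor q$ in $\M \tensor \N$.

The number $1-t$ satisfies the same hypothesis, so $(1-p) \tensor 1$ is equivalent to $1 \tensor (1-q)$. The sum of the two partial isometries is the required unitary.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Introduction.B} and \ref{Introduction.C}]
The unitary equivalences follow from Lemma \ref{Unitaries.A}, by Theorems \ref{Maximal.A} and \ref{Minimal.A} for the pair $(\R, \R)$. The remaining claims are Proposition \ref{Counting.A} and Corollary \ref{Minimal.D}.
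\end{proof}

\section{A Class with Vanishing Square}

The equation $\sqrt 2 \times \sqrt 2 = 2 \times 1$ says that the square of the class $\sqrt 2$ is a multiple of the square of the unit class. To make that square vanish, we pass to a separable subalgebra, and then kill the unit class with a mapping cone. The following theorem contains Theorem \ref{Introduction.A}, since $y \tensor y$ has infinite order in $K_0(B) \tensor K_0(B)$ whenever $y$ has infinite order in $K_0(B)$.

\begin{theorem}\label{Square.A}
There is a separable, unital, simple, purely infinite $C^*$-algebra $B$ such that
\begin{enumerate}
\item $[1_B]$ has infinite order in $K_0(B)$,
\item $[1_B] \times [1_B] = 0$ in $K_0(B \tmax B)$, and
\item $[1_\R] \times [1_B] = 0$ in $K_0(\R \tmax B)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{Maximal.A}, we have $\sqrt 2 \times \sqrt 2 = 2 \times 1$ and $1 \times \sqrt 2 = \sqrt 2 \times 1$ in $K_0(\R \tmax \R)$. Hence, there are a separable unital $C^*$-subalgebra $A \subseteq \R$ and a class $x \in K_0(A)$ of trace $\sqrt 2$ such that
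\begin{equation}\label{Square.B}
x \times x = 2\,[1_A] \times [1_A], \qquad [1_A] \times x = x \times [1_A]
\end{equation}
in $K_0(A \tmax A)$.

Let $C_A$ be the algebra of continuous functions $f: [0,1] \To A$ with $f(0) = 0$ and $f(1) \in \CC 1_A$, and let $D = C_0(\RR) \tensor C_A$. Evaluation at $1$ gives an exact sequence
$$0 \To C_0(\RR^2) \tensor A \xrightarrow{\ \iota\ } D \To C_0(\RR) \To 0.$$
Let $\beta \in K_0(C_0(\RR^2))$ be the Bott class, and define $\theta: K_0(A) \To K_0(D)$ by $\theta(a) = \iota_*(\beta \times a)$. The same construction with $\CC$ in place of $A$ has a contractible middle term, so its index map is an isomorphism. By the naturality of the six-term sequence, the kernel of $\iota_*$ on $K_0$ is therefore generated by $\beta \times [1_A]$. By Bott periodicity, the kernel of $\theta$ is $\ZZ[1_A]$. The trace of $x$ is irrational, so $y = \theta(x)$ has infinite order.

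For all $a, b \in K_0(A)$, the class $\theta(a) \times \theta(b)$ is the image of $(\beta \times \beta) \times (a \times b)$ under the $*$-homomorphism
$$C_0(\RR^4) \tensor (A \tmax A) \iso (C_0(\RR^2) \tensor A) \tmax (C_0(\RR^2) \tensor A) \xrightarrow{\iota \tensor \iota} D \tmax D.$$
Thus, there is a homomorphism $K_0(A \tmax A) \To K_0(D \tmax D)$ that takes $a \times b$ to $\theta(a) \times \theta(b)$. In the same way, there is a homomorphism $K_0(A \tmax A) \To K_0(A \tmax D)$ that takes $a \times b$ to $a \times \theta(b)$. Applying these to \eqref{Square.B}, and using $\theta([1_A]) = 0$, we obtain
\begin{equation}\label{Square.C}
y \times y = 0, \qquad [1_A] \times y = 0.
\end{equation}

Now embed the unitization of $D$ into a separable, unital, simple, purely infinite $C^*$-algebra $E$ by a map that is an isomorphism on $K$-theory. The resulting map $K_0(D) \To K_0(E)$ is injective, and it takes $y$ to the class of a nonzero projection $e \in E$. Let $B = eEe$, which is again simple and purely infinite. It is a full corner, so its inclusion into $E$ is an isomorphism on $K_0$. If $s \in E$ is an isometry with $ss^* \leq e$, then the $*$-homomorphism $E \To B$ given by $c \mapsto scs^*$ induces the inverse isomorphism.

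Altogether, we have a $*$-homomorphism $D \To B$ that is injective on $K_0$, and that takes $y$ to $[1_B]$. This proves (1). Claims (2) and (3) follow from \eqref{Square.C} by naturality.
\end{proof}

The rest of this section records three consequences. First, the class $[1_B]$ cannot be detected rationally by mapping $B$ to an algebra in the bootstrap class, even with an asymptotic morphism. Recall that the maximal tensor product descends to the $E$-theory category of Connes and Higson \cite{ConnesHigson90}.

\begin{corollary}
Let $B$ be as in Theorem \ref{Square.A}, and let $D$ be in the bootstrap class. Every element of $E(B, D)$ takes $[1_B]$ to a torsion element of $K_0(D)$. In particular, if $D$ is the universal UHF algebra, then the natural map $E(B, D) \To \Hom(K_0(B), \QQ)$ is not surjective.
\end{corollary}

\begin{proof}
Let $\xi \in E(B,D)$, and let $z = \xi_*[1_B]$. Then $z \times z = (\xi \tensor \xi)_*([1_B] \times [1_B]) = 0$. By Schochet's theorem, $z \tensor z = 0$ in $K_0(D) \tensor K_0(D)$, so $z$ is torsion. On the other hand, $[1_B]$ has infinite order, so some homomorphism $K_0(B) \To \QQ$ is nonzero on it.
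\end{proof}

Second, Antonini, Azzali and Skandalis \cite{AntoniniAzzaliSkandalis16} define the $K$-theory of $B$ with real coefficients, $K_{*,\RR}(B)$, as the inductive limit of the groups $K_*(B \tmin \M)$ over $\mathrm{II}_1$ factors $\M$. They use it to formulate a localized Baum--Connes conjecture \cite{AntoniniAzzaliSkandalis20}. There is a natural map $K_*(B) \tensor \RR \To K_{*,\RR}(B)$, which is an isomorphism on the bootstrap class. By Theorem \ref{Square.A}(3), it sends the nonzero element $[1_B] \tensor 1$ to zero.

\begin{corollary}
The natural map $K_0(B) \tensor \RR \To K_{0, \RR}(B)$ need not be injective, even for a simple separable $C^*$-algebra $B$. The same holds if real coefficients are defined using maximal tensor products.
\end{corollary}

Third, we can say exactly which von Neumann algebras always have an injective K\"unneth map.

\begin{corollary}
Let $\M$ be a von Neumann algebra, and let $\tensor$ denote either the maximal or the minimal tensor product. The K\"unneth map $K_*(\M) \tensor K_*(D) \To K_*(\M \tensor D)$ is injective for every $C^*$-algebra $D$ iff $\M$ has no nonzero direct summand of type $\mathrm{II}_1$.
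\end{corollary}

\begin{proof}
The K\"unneth map respects finite direct sums, and a properly infinite von Neumann algebra has zero $K$-theory. We may therefore assume that $\M$ is nonzero, and that it is either of type $\mathrm{II}_1$ or finite of type $\mathrm I$.

In the first case, $[1_\M]$ has infinite order because $\M$ has a tracial state, and $\M$ contains $\R$ unitally. By Theorem \ref{Square.A}, the element $[1_\M] \tensor [1_B]$ is nonzero, and is in the kernel.

In the second case, $\M = \prod_n M_n(C(X_n))$ for compact spaces $X_n$, and $K_1(\M) = 0$. Let $X$ be the disjoint union of these spaces. The rank identifies $K_0(\M)$ with the group of continuous functions $X \To \ZZ$ whose supremum norm on $X_n$ is $O(n)$. This is a pure subgroup of $\ZZ^X$, so for every abelian group $H$, the map $K_0(\M) \tensor H \To \ZZ^X \tensor H$ is injective. The map $\ZZ^X \tensor H \To H^X$ is also injective, since it is bijective when $H$ is finitely generated. For $H = K_*(D)$, the composite of these two maps factors through the K\"unneth map, by evaluation at the points of $X$. Hence, the K\"unneth map is injective.
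\end{proof}

\section{Rectangles}

We may picture a projection $p \tensor q$ as a rectangle with sides $s = \tau(p)$ and $r = \tau(q)$. The tensor $s \tensor r \in \RR \tensor_\ZZ \RR$ is unchanged when this rectangle is cut into finitely many smaller rectangles, and the pieces are translated and reassembled. It is the invariant behind Dehn's theorem that a rectangle with incommensurable sides cannot be tiled by finitely many squares \cite{Dehn03}. If we allow countably many pieces, as the von Neumann tensor product does, then only the area $sr$ survives.

One might expect a norm completion to allow only finite dissections, and injectivity of the K\"unneth map expresses that expectation. The Kazhdan projection gives the norm completion access to certain infinite dissections as well, because it is a norm limit of finite sums that nevertheless matches infinitely many pieces of one factor with infinitely many pieces of the other. In the minimal tensor product, the pieces may follow the digits of any real number, and again only the area survives. In the maximal tensor product, they may follow a pattern given by a ratio of characters, but by Proposition \ref{Counting.A}, they may not follow an arbitrary one.

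We have not identified the countable field of balanced numbers for $\R \tmax \R$, beyond showing that it contains every $G$-period. Nor have we determined the whole kernel of the maximal K\"unneth map. Finally, our argument says nothing about the K\"unneth problem when one of the two factors is nuclear.

\section{Appendix: The Characters of $SO(5)$}

We derive the two lemmas of Section 3 from the standard formulas of Weyl \cite{BrockerTomDieck85}. The irreducible representations of $G$ are indexed by their highest weights $(k,l)$, where $k \geq l \geq 0$ are integers. Their characters are
$$\chi_{(k,l)} = \frac{W(k + \frac 3 2,\, l + \frac 1 2)}{W(\frac 3 2, \frac 1 2)},$$
where
$$W(a,b) = (z_1^a - z_1^{-a})(z_2^b - z_2^{-b}) - (z_1^b - z_1^{-b})(z_2^a - z_2^{-a}),$$
and their dimensions are
$$d_{(k,l)} = \tfrac 1 6 (2k+3)(2l+1)(k+l+2)(k-l+1).$$
The Casimir operator $\Omega$ is a symmetric differential operator on $G$. Suitably normalized, it multiplies $\chi_{(k,l)}$ by $k(k+3) + l(l+1)$.

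\begin{proof}[Proof of Lemma \ref{Rotation.B}]
Let $a$ be a smooth real-valued class function, and let $m_{(k,l)} = \int_G a \chi_{(k,l)}$. These numbers are real. Each irreducible character is a unit vector in $L^2(G)$, so the symmetry of $\Omega$ gives $|m_{(k,l)}| \leq k^{-8} \|\Omega^4 a\|_2$ for $k \geq 1$. For each $k$ there are $k+1$ values of $l$, and $d_{(k,l)} = O(k^4)$. Therefore, $\sum |m_{(k,l)}| d_{(k,l)} < \infty$. The series $\sum m_{(k,l)} \chi_{(k,l)}$ converges uniformly to a continuous class function with the same coefficients as $a$, so by the Peter--Weyl theorem, it converges to $a$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Rotation.C}]
Let $\chi_k = \chi_{(k,0)}$, so that $\chi_0 = 1$ and $\chi_1 = 1 + z_1 + z_1^{-1} + z_2 + z_2^{-1}$. Multiplying out, we find that
$$\chi_1 W(a,b) = W(a,b) + W(a+1,b) + W(a-1,b) + W(a,b+1) + W(a,b-1).$$
For $b = \frac 1 2$, the first and last terms cancel. Taking $a = k + \frac 3 2$ with $k \geq 1$, we obtain
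$$\chi_1 \chi_k = \chi_{k+1} + \chi_{k-1} + \chi_{(k,1)}.$$
Together with $\chi_1 \chi_0 = \chi_1$, this gives the stated multiplicities. It also shows that $d_{(k+1,0)} \leq 5\, d_{(k,0)}$, so $d_{(k,0)} \leq 5^k$.
\end{proof}

\end{document}
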